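# Linear growth of the vorticity gradient is generic for one-signed Euler flows in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** For an open and dense set of nonnegative vorticities in $C_c^\infty(\mathbb R^2)$, the solution of the Euler equation satisfies $\|\nabla\omega(t)\|_{L^p}\ge c(1+|t|)$ for all times and all $2\le p\le\infty$. No symmetry, smallness or closeness to a steady state is assumed. This proves the conjectured generic linear growth for one-signed vorticity in the plane. Without a sign condition, we show that for a residual set of Schwartz data the vorticity gradient is unbounded in every $L^p$, $1\le p\le\infty$.

## 1. Introduction

We consider the Euler equation on $\mathbb R^2=\mathbb C$:
$$
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp\psi=(-\partial_2\psi,\partial_1\psi),\qquad \psi=\tfrac1{2\pi}\log|\cdot|*\omega .
$$

Yudovich conjectured that the vorticity gradient grows without bound for a "substantial set" of flows, dense enough to contain arbitrarily small perturbations of every steady flow [Y, MSY]. The quantitative form of the conjecture is that generic smooth solutions exhibit linear growth of the vorticity gradient. See [CS] for this statement and [DE, §3] for background.

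### Previous results

* **Baire genericity, without a rate.** Alazard and Said [AS] proved that $\sup_{t\ge0}\|\nabla\omega(t)\|_{L^p}=\infty$ for a dense $G_\delta$ set of mean-zero data in $W^{1,p}(\mathbb T^2)$, $p>2$. In the plane they proved that $\sup_{t\ge0}\|\omega(t)\|_{H^s}=\infty$ for a dense $G_\delta$ set in $H^s\cap\dot H^{-1}$, $s>1$. The growth occurs along a sequence of times, and it is measured at the regularity that defines the topology.
* **Near stable states.** Nadirashvili [N] and Drivas, Elgindi and Jeong [DEJ] proved generic growth near stable steady states in annular domains. Jeong, Yao and Zhou [JYZ] obtained superlinear growth for open sets of data near certain stable states on $\mathbb T^2$. In the plane, linear growth [CJ] and superlinear growth [JYZ] are known for odd perturbations of the Lamb dipole.
* **The half-plane.** Chen and Sun [CS] obtained linear growth for a dense set of nonnegative data. Their mechanism is linear growth of the diameter of the support, which is impossible for nonnegative vorticity in the plane [ISG].
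* **Special solutions.** Chen and Zhang [CZ] constructed particular planar solutions with much faster growth. Brownfield [B] constructed a simply connected, threefold symmetric patch near the Rankine vortex whose perimeter grows linearly.

To my knowledge, no generic lower bound valid at all large times was known in the plane for data far from equilibrium and without symmetry.

### New results

Write $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$ and
$$
\|f\|_*=\|f\|_{L^\infty}+\int\langle\xi\rangle^2|f(\xi)|\,d\xi .
$$
Let $\mathcal P$ be the set of continuous $f\ge0$ with $\|f\|_*<\infty$. We put $\|\nabla f\|_{L^p}=\infty$ if $\nabla f\notin L^p$.

**Theorem 1.** *There is a set $\mathcal G\subset\mathcal P$, relatively open for $\|\cdot\|_*$, with the following properties.*

**(a)** *For each $\omega_0\in\mathcal G$ there is $c>0$, locally uniform in $\omega_0$, such that*
$$
\|\nabla\omega(t)\|_{L^p}\ge c\,(1+|t|)\qquad\text{for all }t\in\mathbb R,\quad 2\le p\le\infty .
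$$

**(b)** *For each nonzero compactly supported $\omega_*\in\mathcal P$ there is a nonnegative $b\in C_c^\infty$ such that $\omega_*+\varepsilon b\in\mathcal G$ for all sufficiently small $\varepsilon>0$. The support of $b$ can be taken to have arbitrarily small area.*

**(c)** *The set $\mathcal G\cap X$ is open and dense in $\{f\in X:f\ge0\}$ when $X$ is any of the following: $C_c^\infty$ with its usual topology; the Schwartz space $\mathcal S$; $H^s\cap L^1(\langle\xi\rangle^2d\xi)$ with $s>1$; $W^{1,q}\cap L^1(\langle\xi\rangle^2d\xi)$ with $2<q<\infty$.*

By interpolation with the conserved $L^2$ norm, (a) gives $\|\omega(t)\|_{H^s}\gtrsim(1+|t|)^s$ for every $s\ge1$.

**Theorem 2.** *For a residual set of real-valued $\omega_0\in\mathcal S(\mathbb R^2)$, with no sign condition,*
$$
\sup_{t\ge0}\|\nabla\omega(t)\|_{L^p}=\infty\qquad\text{for every }1\le p\le\infty .
$$

In Theorem 2 the topology controls all derivatives and all moments, while the growth is already visible in $W^{1,1}$. I do not obtain a rate for sign-changing data, and I do not treat the torus.

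### The idea

The starting point is the mechanism of [B]. Conservation laws force a thin appendage of a vortex to reach far from the core at all times. Differential rotation must then stretch the appendage, because on the universal cover the fluid cannot slide past it freely.

In [B] the rotation is supplied by stability of the Rankine vortex and the twisting theorem of [DEJ]. We use neither. Conservation of angular momentum makes *every* nonnegative vorticity resemble a point vortex from far away, with a bounded error in the stream function.

Our appendage is a *lasso*: a thin loop attached to the core and surrounding a hole of large area $A$. The flux circulating between the core and a typical point of the hole is at least of order $\log A$, which dominates the bounded error. If the outer edge of the lasso stays short, the fluid in the hole must carry this flux. If the inner edge stays short, that fluid can carry only $O(\log\log A)$. So one of the two edges must grow.

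Both statements are proved by averaging winding numbers of particles, in the spirit of Gambaudo and Ghys [GG]. The first functional is a form of the symplectic action, which also underlies the identity of Shankar used in [AS]. The second is a Grunsky-type kernel for the logarithm.

## 2. Preliminaries

We use the following standard facts about the Yudovich solution with $\|\omega_0\|_*<\infty$; see [MB].

* The velocity is bounded and continuous, and $\psi(t,\cdot)\in C^1$.
* The flow maps $\Phi_t$ are area-preserving homeomorphisms, jointly continuous in time and space, and $\omega(t)=\omega_0\circ\Phi_t^{-1}$. The flow is smooth if $\omega_0\in C_c^\infty$.
* The quantities $\Gamma=\int\omega$, $\int\xi\,\omega$ and $\int|\xi|^2\omega$ are conserved.
* If data converge in $L^1\cap L^\infty$, the solutions converge as distributions at each time.

The letters $x,y,z$ denote particle labels, and $x_t=\Phi_t(x)$. The letters $\xi,\eta$ denote points in space. We write $B_R$ for the open disc of radius $R$ about $0$. We repeatedly use the elementary bounds
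$$
\int\frac{|f(\eta)|}{|\xi-\eta|}\,d\eta\le C\|f\|_{L^1}^{1/2}\|f\|_{L^\infty}^{1/2},
\qquad
\int_S\frac{d\eta}{|\xi-\eta|}\le C|S|^{1/2}. \tag{1}
$$

**Lemma 3.** *Suppose that a vorticity $\omega$ satisfies $|\omega|\le L$, $\int\langle\eta\rangle|\omega|\le L$ and*
$$
\|\omega\|_{L^1(|\eta|>r)}\,\|\omega\|_{L^\infty(|\eta|>r)}\le L/r^2\qquad\text{for all }r>0 .
$$
*Then $|u(\xi)|\le C(L)/\langle\xi\rangle$ and $|2\pi\psi(\xi)-\Gamma\log\langle\xi\rangle|\le C(L)$.*

*Proof.* The velocity is bounded by (1). For $|\xi|\ge1$, split the Biot–Savart integral at $|\eta|=|\xi|/2$. The inner part is at most $CL/|\xi|$. By (1), the outer part is at most $C\sqrt L/|\xi|$.

The inequalities $|\xi-\eta|\le\langle\xi\rangle\langle\eta\rangle$ and $\langle\xi\rangle\le2\langle\eta\rangle\max(1,|\xi-\eta|)$ give
$$
\big|\log|\xi-\eta|-\log\langle\xi\rangle\big|\le\log(2\langle\eta\rangle)+\log^+\frac1{|\xi-\eta|}.
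$$
Integrating against $|\omega(\eta)|$ gives the bound on $\psi$. ∎

### Lassos

A **lasso** consists of four closed Jordan domains $D_1\subset D_2\subset D_3\subset D_4$ with smooth boundaries, each contained in the interior of the next. We think of $D_1$ as the hole and of $D_4\setminus D_1$ as the rope. The vortex core will lie in $D_3\setminus D_2$.

Let $j\in\{1,2\}$. A smooth Jordan curve $\gamma$ is *$j$-admissible at time $t$* if it lies in the interior of $\Phi_t(D_{2j})$ and its open inside contains $\Phi_t(D_{2j-1})$. Its inside is then contained in $\Phi_t(D_{2j})$. Define the weighted lengths
$$
\ell_j(t)=\inf_{\gamma\ j\text{-admissible}}\int_\gamma\langle\xi\rangle\,|d\xi|,\qquad \ell=\ell_1+\ell_2 .
$$

**Lemma 4.** *Let $f\in W^{1,1}_{\rm loc}$ be continuous and let $\lambda_1<\lambda_2$. Suppose that $f<\lambda_1$ on $\Phi_t(\partial D_1\cup\partial D_4)$ and $f>\lambda_2$ on $\Phi_t(\partial D_2\cup\partial D_3)$. Then*
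$$
(\lambda_2-\lambda_1)\,\ell(t)\le\int_{\{\lambda_1<f<\lambda_2\}}\langle\xi\rangle|\nabla f|\,d\xi .
$$

*Proof.* The truncation $\tilde f=\min(\max(f,\lambda_1),\lambda_2)$ is constant near each of the four curves $\Phi_t(\partial D_i)$. A sufficiently fine mollification $f_n$ of $\tilde f$ has the same values on these curves.

By Sard's theorem, almost every $\lambda\in(\lambda_1,\lambda_2)$ is a regular value of $f_n$. For such $\lambda$, the part of $\{f_n=\lambda\}$ in the annulus $\Phi_t(D_{2j}\setminus D_{2j-1})$ is a finite union of disjoint smooth Jordan curves. This union separates the two boundary components of the annulus. Hence one of the curves does so, and that curve is $j$-admissible.

The two annuli are disjoint, so the coarea formula gives
$$
(\lambda_2-\lambda_1)\ell(t)\le\int_{\Phi_t(D_4)}\langle\xi\rangle|\nabla f_n|\,d\xi.
$$
Finally, $\nabla f_n\to\mathbf 1_{\{\lambda_1<f<\lambda_2\}}\nabla f$ in $L^1_{\rm loc}$. ∎

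**Lemma 5.** *For all $R,A>0$ there is a lasso with*
$$
|D_1|=A,\qquad |D_4\setminus D_1|\le\pi(R+1)^2+1,\qquad \overline{B_R}\subset(\operatorname{int}D_3)\setminus D_2 .
$$
*There is also a smooth $b:\mathbb R^2\to[0,1]$, supported in $(\operatorname{int}D_4)\setminus D_1$ and equal to $1$ on $D_3\setminus\operatorname{int}D_2$, such that $\{b>\lambda\}$ is connected for every $0<\lambda<1$.*

*Proof.* Let $D_1$ be a round disc of area $A$, externally tangent to $\overline{B_{R+1}}$. Let $D_2$ be a slightly larger concentric disc that misses $\overline{B_R}$. Then $\overline{B_{R+1}}\cup D_2$ is a Jordan domain. Enlarge it slightly to a smooth Jordan domain $D_3$, and add a thin collar to obtain $D_4$. The total area added in these three enlargements can be made less than $1$.

Let $b=1$ on $D_3\setminus\operatorname{int}D_2$, and let it decrease smoothly to $0$ along the normal segments of the collars $D_2\setminus D_1$ and $D_4\setminus D_3$. ∎

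The area of the rope in Lemma 5 is bounded independently of $A$.

## 3. The lasso inequality

**Theorem 6.** *For every $N\ge2$ there are constants $A_0(N)\ge\max(N,100)$ and $C(N)$ with the following property. Consider a solution with $\|\omega_0\|_*<\infty$, of any sign, and a lasso. Assume that for $0\le t\le T$:*

* **(H1)** *$N^{-1}\le\Gamma\le N$, $\ |u(t,\xi)|\le N/\langle\xi\rangle$, and $|2\pi\psi(t,\xi)-\Gamma\log\langle\xi\rangle|\le N$;*
* **(H2)** *$A:=|D_1|\ge A_0(N)$ and $|D_4\setminus D_1|\le N$;*
* **(H3)** *a fixed probability measure $\mu$ on $D_3\setminus D_2$, with density at most $N$, satisfies $\int\log\langle z_t\rangle\,d\mu(z)\le N$.*

*Then*
$$
T\le C(N)\,A\,\big(\ell(0)+\ell(T)\big).
$$

In this section $C$ depends only on $N$. Note that $|D_4|\le2A$. Define
$$
w_t(\xi,\eta)=\operatorname{Im}\frac{u(t,\xi)-u(t,\eta)}{\xi-\eta}.
$$
This function is symmetric, and $\frac d{dt}\arg(x_t-y_t)=w_t(x_t,y_t)$. By (1), (H1) and area preservation,
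$$
\frac1A\iint_{D_4\times D_4}|w_t(x_t,y_t)|\,dx\,dy\le\frac C{\sqrt A}\int_{\Phi_t(D_4)}|u|\,d\xi\le C. \tag{2}
$$

We estimate in two ways the total rate at which the fluid in the hole winds around the core:
$$
W(t)=\int\!\!\int_{D_1}w_t(y_t,z_t)\,dy\,d\mu(z).
$$

### 3.1. The outer edge

**Proposition 7.**
$$
\int_0^TW\,dt\ge\Big(\frac\Gamma2\log A-C\Big)T-CA\big(\ell_2(0)+\ell_2(T)\big).
$$

*Proof.* **Step 1: the functional.** Fix $x\in D_1$ and $z\in D_3\setminus D_2$. For $y\notin D_4$, let $\Theta_t(y)$ be the increment of $\arg(\xi-y_t)$ as $\xi$ runs along a path from $x_t$ to $z_t$ in $\Phi_t(D_4)$. This domain is simply connected and omits $y_t$, so the choice of path does not matter.

Using a path transported by the flow, we see that $\Theta_t(y)$ is continuous in $(t,y)$. It is an argument of $(z_t-y_t)/(x_t-y_t)$. Hence
$$
\partial_t\Theta_t(y)=w_t(z_t,y_t)-w_t(x_t,y_t). \tag{3}
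$$

Take $R$ so large that $\Phi_t(D_4)\subset B_{R/2}$ for $0\le t\le T$. Let $\chi_R$ be a smooth radial cutoff, equal to $1$ on $B_R$ and $0$ outside $B_{2R}$, with $|\nabla\chi_R|\le C/R$. Set
$$
F(t)=\int_{\mathbb C\setminus D_4}\chi_R(y_t)\,\Theta_t(y)\,dy .
$$

The mean of $1/(\xi-\eta)$ over the circle $|\eta|=r$ is $1/\xi$ if $r<|\xi|$, and $0$ if $r>|\xi|$. Therefore
$$
\int\frac{\chi_R(\eta)}{\xi-\eta}\,d\eta=\pi\bar\xi\qquad(|\xi|<R), \tag{4}
$$
where $d\eta$ is area measure. For any piecewise smooth path $\sigma$ from $x_t$ to $z_t$ in $\Phi_t(D_4)$, Fubini's theorem now expresses $F$ as a contour integral:
$$
F(t)=\operatorname{Im}\int_\sigma\Big(\pi\bar\xi-\int_{\Phi_t(D_4)}\frac{d\eta}{\xi-\eta}\Big)d\xi .
$$
In particular, $F$ does not depend on $R$. By (1),
$$
|F(t)|\le C\sqrt A\int_\sigma\langle\xi\rangle|d\xi|. \tag{5}
$$

**Step 2: bound by weighted length.** Let $\gamma$ be $2$-admissible at time $t$, and put $\Lambda=\int_\gamma\langle\xi\rangle|d\xi|$. The curve encloses area at least $A$, so its length exceeds $1$. Considering an arc of length $1$ that starts at a point of $\gamma$ farthest from $0$, we get
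$$
\max_\gamma\langle\xi\rangle\le\Lambda+1\le2\Lambda.
$$
The same bound on $\langle\xi\rangle$ holds inside $\gamma$.

Both $x_t$ and $z_t$ lie inside $\gamma$. Join each to a nearest point of $\gamma$ by a segment. These segments have length at most $\sqrt A$, because the inside of $\gamma$ has area at most $2A$. Together with an arc of $\gamma$ they form a path $\sigma$ of weighted length at most $(1+4\sqrt A)\Lambda$. Thus (5) gives
$$
|F(t)|\le CA\,\ell_2(t), \tag{6}
$$
uniformly in $x$ and $z$.

**Step 3: evolution.** Put
$$
\alpha_t(\xi)=\pi\operatorname{Im}\big(\bar\xi\,u(t,\xi)\big)-2\pi\psi(t,\xi).
$$
We claim that
$$
F(T)-F(0)=\int_0^T\Big[\alpha_t(z_t)-\alpha_t(x_t)-\int_{D_4}\big(w_t(z_t,y_t)-w_t(x_t,y_t)\big)dy\Big]dt. \tag{7}
$$

Differentiate $\chi_R(y_t)\Theta_t(y)$ using (3), and integrate in $t$ and $y$. Fubini's theorem applies because $|w_t(\xi,\eta)|\le2N/|\xi-\eta|$. We will let $R\to\infty$ with everything else fixed.

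Where $R\le|y_t|\le2R$, each of $\Theta_t$, $u$ and $\nabla\chi_R$ is $O(1/R)$. So the term in which the derivative falls on $\chi_R(y_t)$ contributes $O(1/R)$.

Write the other term as an integral over $\mathbb C$ minus an integral over $D_4$. The second of these appears in (7). For the first, observe that
$$
-\operatorname{Im}\frac{u(\eta)}{\xi-\eta}=\nabla\psi(\eta)\cdot\nabla_\eta\log|\eta-\xi| .
$$
Using (4) and $\Delta\log|\cdot|=2\pi\delta_0$, we obtain for $|\xi|<R$
$$
\int\chi_R(\eta)\,w_t(\xi,\eta)\,d\eta=\alpha_t(\xi)-\int\psi\,\nabla\chi_R\cdot\nabla_\eta\log|\eta-\xi|\,d\eta .
$$
Subtract this identity at $\xi=x_t$ from the same identity at $\xi=z_t$. On the support of $\nabla\chi_R$ we have $\psi=O(\log R)$, and the two logarithmic gradients differ by $O(R^{-2})$. The difference of the last terms is therefore $O(R^{-1}\log R)$. Letting $R\to\infty$ proves (7).

**Step 4: averaging.** Average (7) against $A^{-1}\mathbf 1_{D_1}(x)\,dx\,d\mu(z)$.

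By (H1), $|\alpha_t(\xi)+\Gamma\log\langle\xi\rangle|\le C$. Among sets of area $A$, the centred disc minimizes the integral of $\log|\xi|$. Hence
$$
\frac1A\int_{D_1}\log\langle x_t\rangle\,dx\ge\frac12\log\frac A\pi-\frac12 .
$$
With (H3), this shows that the average of $\alpha_t(z_t)-\alpha_t(x_t)$ is at least $\frac\Gamma2\log A-C$.

The average of $\int_{D_4}w_t(x_t,y_t)\,dy$ is bounded by (2). The average of $\int_{D_4}w_t(z_t,y_t)\,dy$ differs from $W(t)$ by at most $C$, by (1) and $|D_4\setminus D_1|\le N$. Combining these facts with (6) proves the proposition. ∎

### 3.2. The inner edge

**Proposition 8.**
$$
\Big|\int_0^TW\,dt\Big|\le CT\log\log A+CA\big(\ell_1(0)+\ell_1(T)\big).
$$

*Proof.* **Step 1: coordinates.** We move a core particle to the origin without moving distant points. Choose a smooth $\varphi:[0,\infty)\to[0,1]$ with $\varphi=1$ on $[0,1]$, $\varphi=0$ on $[4,\infty)$ and $|\varphi'|\le\frac12$. Set
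$$
Y(\xi,\eta)=\xi-\eta\,\varphi\big(|\xi|/\langle\eta\rangle\big).
$$
The map $Y(\cdot,\eta)$ is the identity minus a smooth $\frac12$-Lipschitz map. It is therefore a diffeomorphism of $\mathbb C$, and
$$
\Big|\frac{Y(\xi,\eta)-Y(\xi',\eta)}{\xi-\xi'}-1\Big|\le\frac12 . \tag{8}
$$
Moreover $Y(\eta,\eta)=0$, $\ |D_\eta Y|\le3$, and $Y(\xi,\eta)=\xi$ for $|\xi|\ge4\langle\eta\rangle$.

Fix $z\in D_3\setminus D_2$ and put $a_t(x)=Y(x_t,z_t)$. This function does not vanish on the simply connected set $[0,T]\times D_2$. So it has a continuous logarithm $h_t(x)$ there, which is $C^1$ in $t$. For $x,y\in D_2$ set
$$
\zeta=\zeta_t(x,y)=h_t(x)-h_t(y).
$$
Since $a_t$ is injective, $\zeta\notin2\pi i\mathbb Z$ when $x\ne y$. In other words, the lifts of the hole to the universal cover of the punctured plane are disjoint.

Write $a=a_t(x)$ and $a'=a_t(y)$. Integrating the exponential along the segment from $h_t(y)$ to $h_t(x)$ gives $|a-a'|\le|\zeta|\max(|a|,|a'|)$. Hence
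$$
\frac1{|\zeta|}\le1+\frac{|a|}{|a-a'|}. \tag{9}
$$

**Step 2: the functional.** Define
$$
Q_t(x,y)=\frac{\sinh(\zeta/2)}{\zeta/2}=\frac{a_t(x)-a_t(y)}{\zeta}\;e^{-(h_t(x)+h_t(y))/2}, \tag{10}
$$
with $Q_t(x,x)=1$. This function is continuous and nowhere zero on $[0,T]\times D_2\times D_2$. Let $G_t(x,y)$ be its continuous argument that vanishes when $x=y$. We claim that
$$
\frac1A\int\!\!\iint_{D_1\times D_1}|G_t(x,y)|\,dx\,dy\,d\mu(z)\le CA\,\ell_1(t). \tag{11}
$$

Fix $t$ and $y\in D_1$, and regard $G_t$ as a function of $a\in a_t(\operatorname{int}D_2)$. On this open set $h_t$ is a holomorphic branch of $\log a$. Thus $G_t=\operatorname{Im}\log Q_t$ is harmonic in $a$, including at $a=a'$, where it vanishes. By (9) and (10),
$$
|\partial_a\log Q_t|=\Big|\frac1{a-a'}-\frac1{2a}-\frac1{a\zeta}\Big|\le\frac2{|a-a'|}+\frac2{|a|}.
$$

Let $\gamma$ be $1$-admissible at time $t$. For $x\in D_1$, both $a_t(x)$ and $a'$ lie inside the curve $Y(\gamma,z_t)$. By the maximum principle, $|G_t(x,y)|$ is at most the oscillation of $G_t$ on this curve. Integrating the derivative along the curve and using (8), we get
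$$
|G_t(x,y)|\le6\int_\gamma\Big(\frac1{|\xi-y_t|}+\frac1{|\xi-z_t|}\Big)|d\xi| .
$$
By (1) and area preservation,
$$
\int_{D_1}\frac{dy}{|\xi-y_t|}\le C\sqrt A,\qquad \int\frac{d\mu(z)}{|\xi-z_t|}\le C.
$$
This proves (11).

**Step 3: evolution.** Let $x\ne y$ be in $D_1$. By (8) and $a_t(z)=0$, the three ratios
$$
\frac{a_t(x)-a_t(y)}{x_t-y_t},\qquad\frac{a_t(x)}{x_t-z_t},\qquad\frac{a_t(y)}{y_t-z_t}
$$
stay within distance $\frac12$ of $1$. So the argument of each changes by at most $\pi/3$ between times $0$ and $T$. Taking increments of the argument in (10) gives
$$
\begin{aligned}
\Big|\frac12\int_0^T\big(w_t(x_t,z_t)+w_t(y_t,z_t)\big)dt\Big|
\le{}&|G_0|+|G_T|+\pi+\int_0^T|w_t(x_t,y_t)|\,dt\\
&+\int_0^T\frac{|\dot h_t(x)|+|\dot h_t(y)|}{|\zeta_t(x,y)|}\,dt .
\end{aligned}
$$

Integrate over $x,y\in D_1$ against $A^{-1}dx\,dy\,d\mu(z)$. Using (2), (11) and $\ell_1\ge1$, we obtain
$$
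\Big|\int_0^TW\,dt\Big|\le CA\big(\ell_1(0)+\ell_1(T)\big)+CT+2\int_0^T\!\!\int I(t,z)\,d\mu(z)\,dt,
$$
where
$$
I(t,z)=\int_{D_1}|\dot h_t(x)|\,m(x)\,dx,\qquad m(x)=\frac1A\int_{D_1}\frac{dy}{|\zeta_t(x,y)|}.
$$
It remains to prove that $I(t,z)\le C\log\log A$ for all $t$ and $z$.

**Step 4: bounds on $m$.** Put $\rho=\sqrt A$ and $s=|a_t(x)|/\rho$. By (9), (8) and (1), every measurable $S\subset D_1$ satisfies
$$
\frac1A\int_S\frac{dy}{|\zeta_t(x,y)|}\le\frac{|S|}A+Cs .
$$

Suppose $s\le\frac12$, and take $S=\{y\in D_1:|a_t(y)|<\rho\sqrt s\}$. Since $|y_t-z_t|\le2|a_t(y)|$, we have $|S|\le4\pi As$. For $y\notin S$ we have $|\zeta|\ge|\operatorname{Re}\zeta|\ge\frac12\log(1/s)$. This, together with the choice $S=D_1$ for general $s$, gives
$$
m(x)\le C(1+s)\quad\text{for all }s,\qquad m(x)\le\frac C{\log(1/s)}\quad\text{for }s\le\tfrac12 . \tag{12}
$$

**Step 5: the bound on $I$.** We have $|\dot h_t|=|\dot a_t|/|a_t|$.

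First consider those $x$ with $|x_t|\le4\langle z_t\rangle$. For them,
$$
|\dot a_t(x)|\le C\big(|u(t,x_t)|+|u(t,z_t)|\big)\le C/\langle x_t\rangle.
$$
By (8) and (12),
$$
|\dot h_t(x)|\,m(x)\le\frac C{\langle x_t\rangle|x_t-z_t|}+\frac C{\rho\langle x_t\rangle}.
$$
The second term has integral at most $C$ over $D_1$, by (1). For the first term, the inequality $\langle\xi\rangle+|\xi-\eta|\ge\langle\eta\rangle$ gives
$$
\int_{|\xi|\le4\langle\eta\rangle}\frac{d\xi}{\langle\xi\rangle|\xi-\eta|}\le\frac1{\langle\eta\rangle}\int_{|\xi|\le4\langle\eta\rangle}\Big(\frac1{\langle\xi\rangle}+\frac1{|\xi-\eta|}\Big)d\xi\le C .
$$

Now consider those $x$ with $|x_t|>4\langle z_t\rangle$. For them $|x_t|>4$, $\ a_t(x)=x_t$ and $\dot a_t(x)=u(t,x_t)$. So $|\dot h_t(x)|\le N/|x_t|^2$. By (12) and (1), their contribution to $I$ is at most
$$
C\int_4^{\rho/2}\frac{dr}{r\log(\rho/r)}+\frac C\rho\int_{\Phi_t(D_1)}\frac{d\xi}{|\xi|}\le C\log\log A .
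$$
This proves the proposition. ∎

*Proof of Theorem 6.* Propositions 7 and 8 used only that $A\ge\max(N,100)$. Together they give
$$
\Big(\frac{\log A}{2N}-C\log\log A\Big)T\le CA\big(\ell(0)+\ell(T)\big).
$$
Choose $A_0(N)$ so that the coefficient of $T$ is at least $1$ for all $A\ge A_0(N)$. ∎

## 4. Proof of Theorem 1

Let $M\ge2$. Suppose that $\omega_0\in\mathcal P$ and a lasso satisfy
$$
\|\omega_0\|_*<M,\qquad\int_{D_3\setminus D_2}\omega_0>\frac1M,\qquad|D_4\setminus D_1|\le M. \tag{13}
$$

Since $\omega\ge0$, conservation of circulation and angular momentum gives $\|\omega(t)\|_*<M$ for all $t$. Thus Lemma 3 applies at every time with $L=M^2$.

Let $\mu$ be the restriction of $\omega_0\,dz$ to $D_3\setminus D_2$, normalized to have mass one. Its density is at most $M^2$, and
$$
\int\log\langle z_t\rangle\,d\mu(z)\le M\int\langle\xi\rangle^2\omega(t,\xi)\,d\xi\le M^2.
$$
Hence (H1) and (H3) hold for all times with a constant $N=N(M)\ge M$ that does not depend on the lasso.

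Define $\mathcal G$ to be the set of $\omega_0\in\mathcal P$ for which there exist $M\ge2$ and a lasso satisfying (13) and
$$
|D_1|\ge A_0(N(M)),\qquad\max_{\partial D_1\cup\partial D_4}\omega_0<\min_{\partial D_2\cup\partial D_3}\omega_0 . \tag{14}
$$
For fixed $M$ and a fixed lasso, the conditions on $\omega_0$ are strict inequalities between quantities that are continuous for $\|\cdot\|_*$. So $\mathcal G$ is relatively open.

**Proof of (a).** Since $\ell\ge1$, Theorem 6 gives $t\le CA(1+\ell(0))\,\ell(t)$ for $t\ge0$. Thus
$$
\ell(t)\ge c_1(1+t),
$$
where $c_1>0$ depends only on $M$ and the lasso.

Choose $\lambda_1<\lambda_2$ strictly between the maximum and the minimum in (14). Then $0<\lambda_1<M$. Vorticity is transported, so whenever $\nabla\omega(t)\in L^1_{\rm loc}$, Lemma 4 gives
$$
c_1(\lambda_2-\lambda_1)(1+t)\le\int_{\{\omega(t)>\lambda_1\}}\langle\xi\rangle|\nabla\omega(t)|\,d\xi . \tag{15}
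$$

We remove the weight by using angular momentum once more. If $p\ge2$, the conjugate exponent satisfies $1\le p'\le2$, so
$$
\int_{\{\omega(t)>\lambda_1\}}\langle\xi\rangle^{p'}d\xi\le\frac1{\lambda_1}\int\langle\xi\rangle^2\omega(t)\,d\xi\le\frac M{\lambda_1}.
$$
Hölder's inequality in (15) now yields
$$
\|\nabla\omega(t)\|_{L^p}\ge\frac{c_1\lambda_1(\lambda_2-\lambda_1)}M\,(1+t).
$$

The same $M$, lasso, $\lambda_1$ and $\lambda_2$ work in a neighbourhood of $\omega_0$. For negative times, apply the argument to the solution $\omega(-t,\bar\xi)$ and the reflected lasso.

**Proof of (b).** Choose $R$ with $\operatorname{supp}\omega_*\subset B_R$. Then choose
$$
M>\max\Big\{2,\ \|\omega_*\|_*,\ \Big(\int\omega_*\Big)^{-1},\ \pi(R+1)^2+1\Big\}.
$$
Take the lasso of Lemma 5 with $A=A_0(N(M))$. The function $\omega_*$ vanishes on all four boundary curves.

Let $b\ge0$ be any function in $C_c^\infty$ that equals $1$ on $\partial D_2\cup\partial D_3$ and $0$ on $\partial D_1\cup\partial D_4$. It can be supported in an arbitrarily thin neighbourhood of $\partial D_2\cup\partial D_3$. For every $\varepsilon>0$ with $\|\omega_*+\varepsilon b\|_*<M$, the function $\omega_*+\varepsilon b$ satisfies (13) and (14).

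**Proof of (c).** Each listed space $X$ consists of continuous functions, and $\|\cdot\|_*$ is continuous on it. This gives openness. Nonzero compactly supported functions are dense in the nonnegative cone of $X$, and $\varepsilon b\to0$ in $X$ as $\varepsilon\to0$. So (b) gives density. ∎

**Remark.** For nonnegative compactly supported data, the support of $\omega(t)$ lies in a disc of radius $C(1+|t|)^{1/4}$. This is proved in [CFW], which removes a logarithmic factor from the bound in [ISG]. For compactly supported $\omega_0\in\mathcal G$, inequality (15) therefore also gives
$$
\|\nabla\omega(t)\|_{L^1}\gtrsim(1+|t|)^{3/4}.
$$

## 5. Proof of Theorem 2

For sign-changing data, angular momentum no longer confines the vorticity. We argue by contradiction and obtain the confinement from the assumed bound on the gradient.

**Step 1: reduction.** Define
$$
g(f)=\sup\Big\{\int f\operatorname{div}v:\ v\in C_c^\infty(\mathbb R^2;\mathbb R^2),\ \|v\|_{L^1}\le1,\ \|v\|_{L^\infty}\le1\Big\}.
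$$
This quantity has three properties.

* It satisfies $g(f)\le\|\nabla f\|_{L^p}$ for every $1\le p\le\infty$.
* It is lower semicontinuous under distributional convergence.
* If $f\in C_c^\infty$ has support of area at most $K$, where $K\ge1$, then $\|\nabla f\|_{L^1}\le Kg(f)$. To see this, test with mollifications of $-K^{-1}\mathbf 1_{\{\nabla f\ne0\}}\nabla f/|\nabla f|$.

By the second property, the sets
$$
E_M=\{\omega_0\in\mathcal S:\ g(\omega(t))\le M\text{ for all }t\ge0\},\qquad M\in\mathbb N,
$$
are closed. By the first, it suffices to show that each $E_M$ has empty interior.

Suppose that $E_M$ contains a nonempty open set $\mathcal O$. Choose $\omega_*\in\mathcal O\cap C_c^\infty$ with $\Gamma_*=\int\omega_*\ne0$. The symmetry $\omega(t,\xi)\mapsto-\omega(t,\bar\xi)$ preserves $E_M$, so we may assume that $\Gamma_*>0$.

**Step 2: the perturbation.** Choose $R$ with $\operatorname{supp}\omega_*\subset B_R$. Let $b_0\in C_c^\infty(B_{R+1})$ be radial and nonincreasing, with $b_0=1$ on $B_R$. Fix $\delta\in(0,1]$ such that $\omega_*+\delta b_0\in\mathcal O$.

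Given $A$, take the lasso and the function $b$ of Lemma 5, with $R+1$ in place of $R$. The rope has area at most $K=\pi(R+2)^2+1$. Choose $\varepsilon>0$ so small that $\|\varepsilon b\|_*\le1$ and
$$
\omega_0:=\omega_*+\beta\in\mathcal O,\qquad\text{where }\beta=\delta b_0+\varepsilon b .
$$
In the rest of the proof, the constants $C$ may depend on $M,\omega_*,R,b_0,\delta$, but **not on $A$, $\varepsilon$ or $t$**.

We have $0\le\beta\le2$ and $|\omega_0|\le C\beta$. For $0<\lambda<\varepsilon$, the set $\{\beta>\lambda\}$ equals $\{b>\lambda/\varepsilon\}$. For $\varepsilon\le\lambda<\varepsilon+\delta$, it is a centred disc. Thus every nonempty set $\{\beta>\lambda\}$ with $\lambda>0$ is connected and contains $0$.

**Step 3: confinement.** Put $\beta_t=\beta\circ\Phi_t^{-1}$ and $o_t=\Phi_t(0)$. The function $\beta_t$ is constant on $\Phi_t(B_R)$, and it equals $\omega(t)$ outside $\Phi_t(\operatorname{supp}\omega_*)$. The support of $\omega(t)$ has area at most $K$. Hence
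$$
\|\nabla\beta_t\|_{L^1}\le\|\nabla\omega(t)\|_{L^1}\le KM. \tag{16}
$$

Let $\xi\neq o_t$ and $0<\lambda<\beta_t(\xi)$. The connected set $\{\beta_t>\lambda\}$ contains both $o_t$ and $\xi$. It therefore meets every line that crosses the segment $[o_t,\xi]$ perpendicularly. On each such line the compactly supported function $\beta_t$ has variation at least $\lambda$. Integrating over these lines, using (16) and letting $\lambda\uparrow\beta_t(\xi)$, we get
$$
\beta_t(\xi)\,|\xi-o_t|\le KM. \tag{17}
$$

It follows that $|\xi-o_t|\,|\omega(t,\xi)|\le C$. By conservation of $\int\xi\,\omega$ and the bound on the area of the support,
$$
\Gamma|o_t|\le\Big|\int\xi\,\omega_0\,d\xi\Big|+\int|\xi-o_t|\,|\omega(t,\xi)|\,d\xi\le C .
$$
Since $\Gamma\ge\Gamma_*$, we have $|o_t|\le C$. Combining this with (17) and $\beta_t\le2$ gives
$$
|\omega(t,\xi)|+\beta_t(\xi)\le\frac C{\langle\xi\rangle}. \tag{18}
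$$

**Step 4: contradiction.** By (18) and the bound on the area of the support, Lemma 3 applies at all times $t\ge0$ with $L\le C$. Also $\Gamma_*\le\Gamma\le C$.

Let $\mu$ be the uniform probability measure on $B_R\subset D_3\setminus D_2$. For $z\in B_R$ we have $\beta_t(z_t)\ge\delta$, so (18) gives $\langle z_t\rangle\le C$.

Thus (H1) and (H3) hold for all $t\ge0$ with a constant $N\ge K$ that is independent of $A$ and $\varepsilon$. Now fix $A=A_0(N)$, and then choose $\varepsilon$ as in Step 2. Theorem 6 shows that $\ell(t)\to\infty$.

On the other hand, apply Lemma 4 to $\beta_t$ with $\lambda_1=\varepsilon/3$ and $\lambda_2=2\varepsilon/3$. By (18), $\langle\xi\rangle\le C/\varepsilon$ on $\{\beta_t>\varepsilon/3\}$. Together with (16), this gives $\ell(t)\le C/\varepsilon^2$ for all $t\ge0$. This contradiction proves Theorem 2. ∎
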